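\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\KM}{\mathrm{KM}}
\newcommand{\Tilt}{\mathrm{Tilt}}
\newcommand{\gmod}[1]{\hat{\mf{g}}\textnormal{-mod}^I_{#1}}
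\newcommand{\mxd}[1]{\operatorname{Rep}^{\mathrm{mxd}}_{#1}(G)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}

\title{The Iwahori Kazhdan--Lusztig Equivalence by Deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short algebraic proof of the theorem of Chen and Fu, conjectured by Gaitsgory, which identifies the DG category of Iwahori-integrable representations of an affine Lie algebra with that of the mixed quantum group. The two sides are deformed and compared in codimension one, and tilting modules are carried from one to the other. No bound involving the Coxeter number is needed.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{What is Proved Here}

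Affine Lie algebras and quantum groups have different origins, yet much the same representation theory. Let $G$ be a connected reductive group over $\C$. Kazhdan and Lusztig \cite{KL} showed that at negative or irrational level, small cases aside, the representations of $\hat{\mf g}$ integrable for the arc group form the same category as the integrable representations of Lusztig's quantum group. Gaitsgory \cite{Ga1} suggested enlarging both sides:
\begin{itemize}
\item $\gmod{\kappa}$ is the renormalized derived category of level $\kappa$ representations that are integrable only for the Iwahori subgroup $I$;
\item $\mxd{q}$ is the renormalized derived category of the mixed quantum group, which has divided powers in its positive half only.
\end{itemize}
He conjectured that these are equivalent, and Chen and Fu \cite[Theorem 1.1.2]{CF} proved it using factorization algebras. We prove it by elementary representation theory.

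\begin{theorem}[Main Theorem]\label{thm:main}
Let $\kappa$ be a non-critical level satisfying Condition \ref{cond}, and let $q$ be the corresponding quantum parameter. There is an equivalence of DG categories
\[\gmod{\kappa}\simeq\mxd{q}.\]
\end{theorem}

Here non-critical means that $\kappa-\kappa_{\mathrm{crit}}$ is non-degenerate, so that $q$ is defined.

\begin{condition}\label{cond}
On each simple factor write $\kappa=\frac{c-h^\vee}{2h^\vee}\mathrm{Kil}$. Then either $c\notin\Q$, or the numerator of $c$ exceeds the lacing number $d$ of that factor in absolute value.
\end{condition}

Three comments on the statement:
\begin{itemize}
\item Condition \ref{cond} holds at every level treated in \cite{CF}. The further bound imposed there, in terms of Coxeter numbers, plays no role in the proof.
\item We define the De Concini--Kac algebra by specialization, as in \cite{DK,Ga2}. Chen and Fu define it by the Serre relations, assuming their bound. Appendix \ref{app} checks that the definitions then agree.
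\item We do not compare our functor with those of \cite{CF} or \cite{KL}, and we say nothing about monoidal structures.
\end{itemize}

\subsection{Proof via Deformation}

We deform the highest weights and the level over a power series ring $R$. Generically, no two Verma modules are linked. In codimension one they are linked in pairs, and the determinant formulas give the same pairs on both sides. The order within a pair can differ. To correct this, we replace affine Verma modules by Wakimoto modules, which we construct by Ore localization.

Each side has an exact functor $\V$ that takes these standard modules to free $R$-modules of rank one. We show that $\V$ is faithful on standard modules at the closed point. It follows that the exact category of modules with standard flags is determined in codimension one, and so is the same on both sides.

Finally, affine tilting modules have Wakimoto flags, so they can be moved to the quantum side. There they again generate and have no higher extensions. Reduction modulo the maximal ideal gives the theorem.

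\subsection{Technical Aspects}

Beyond the definitions and general homological algebra, the proof quotes only the following:
\begin{enumerate}
\item the Casimir operators, the irreducibility criteria for Verma modules \cite{KK,DK}, and the quantum PBW theorem;
\item the existence of projective and tilting modules in deformed category $\cO$ \cite{Fi1,Ro};
\item for positive levels, the duality between opposite levels \cite[\S1.3]{Ga1}.
\end{enumerate}
It uses no sheaves, no localization theorem, no character formula and no result of \cite{CF} or \cite{KL}.

\subsection{Additional Remarks}

\paragraph{Closest Earlier Work}
Losev \cite{Lo1} identified the blocks of quantum category $\cO$ at odd roots of unity with hearts in affine Hecke categories; see also his lectures \cite{Lo2} and the work of Situ \cite{Si}. From \cite{Lo1} we take the deformation over the affine Cartan, the use of Whittaker coinvariants, and the idea of comparing the images of all standardly filtered objects. Theorem \ref{thm:compare} is a version of his Rouquier--Soergel theory, which in turn builds on \cite{So,AJS,Fi2,Ro}.

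Two steps are, to our knowledge, new. The first is the direct proof of faithfulness in Proposition \ref{prop:whit}, which covers even orders as well. The second is the treatment of higher extensions. Losev obtains the required highest weight structure on the affine side from the coherent realization of the Hecke category and from modular representation theory. We use Lemma \ref{lem:tilt} instead.

Another route to the theorem combines \cite{CDR} with \cite{Ya}. It passes through Whittaker sheaves and again uses factorization modules.

\paragraph{Other Sources}
Twisting functors, and Wakimoto modules as limits of twisted Verma modules, are due to Arkhipov \cite{Ark}; see also \cite{Ara}. Arakawa \cite[\S4]{Ara} proved that undeformed tilting modules have Wakimoto flags, and \cite{AB} has a geometric analogue. Our proof of that fact is a finite form of Voronov's vanishing argument \cite{Vo}. The homomorphism $\psi$ of Section \ref{sec:whit} is due to Feigin and Sevostyanov \cite{Se}. Reducing singular vectors by simple reflections goes back to Shapovalov.

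\section{Proof Outline}

This section fixes the definitions, states three theorems and deduces Theorem \ref{thm:main} from them. The three theorems are proved in Sections \ref{sec:compare}, \ref{sec:quantum} and \ref{sec:km}.

\subsection{Conventions}

\paragraph{Categories}
DG categories are cocomplete and $\C$-linear. The \emph{hull} of a set of objects is the smallest full triangulated subcategory containing it. For an exact category $\cF$, we write $\Ext_\cF$ for Yoneda extensions, that is, morphisms in $D^b(\cF)$.

\paragraph{Root Data}
Except in the last two steps of Section \ref{sec:mainproof}, $G$ is simple and simply connected and $c\notin\Q_{\ge0}$. Let $\mf t$ be a Cartan subalgebra and $P\supset Q$ the weight and root lattices. Long roots have square length $2$. We use the standard symbols $\alpha_i$, $a_{ij}$, $\rho$, $Q_+$ and the dot action, and put $\hgt\lambda=\langle\lambda,\rho^\vee\rangle$.

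Let $\tilde{\mf g}=\mf n^-\oplus\mf h\oplus\mf n$ be the affine Kac--Moody algebra, including the derivation $D$, and let $\mf b=\mf h\oplus\mf n$. The symbols $\delta$, $\Lambda_0$, $\hat\rho=\rho+h^\vee\Lambda_0$ and $\hat Q_+$ have their usual meaning.

\subsection{The Two Categories}\label{sec:cats}

For a root $\alpha$ of $\mf g$ put
\[v_\alpha=\exp\frac{\pi\sqrt{-1}\,(\alpha,\alpha)}{2(c+\hbar)}\in\C[[\hbar]],\qquad \zeta_\alpha=v_\alpha|_{\hbar=0},\qquad q(\alpha)=\zeta_\alpha^2 .\]
Write $v_i,\zeta_i$ when $\alpha=\alpha_i$. Condition \ref{cond} gives
\begin{equation}\label{eq:small}
\zeta_\alpha^{2k}\neq1\qquad(1\le k\le d).
\end{equation}

In the quantum group over $\C((\hbar))$ with parameters $v_i$, let $U^-$, $U^0$ and $U^+$ be the $\C[[\hbar]]$-subalgebras generated by the $F_i$, the $K_i^{\pm1}$ and the divided powers $E_i^{(n)}$ respectively. The mixed quantum group is the subalgebra $U=U^-U^0U^+$. A bar denotes reduction to $\C$, so that $\bar U^-=U_q^{\mathrm{KD}}(N^-)$ and $\bar U^+=U_q^{\mathrm{Lus}}(N)$.

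Given \eqref{eq:small}, the PBW theorem says the following (\cite[\S1.7]{DK}, \cite[Chapter 8]{Ja}). The lattices $U^-$ and $U^+$ are graded duals under the Drinfeld pairing. The algebra $\bar U^-$ has a filtration whose associated graded algebra is a skew polynomial ring on the root vectors. In particular, $\bar U^-$ is a Noetherian domain.

Let $\cH^\KM$ be the abelian category of smooth $(\hat{\mf g}_\kappa,I)$-modules. Let $\cH^q$ be the category of $P$-graded $\bar U$-modules on which $\bar U^+$ acts locally nilpotently and $K_i$ acts in degree $\lambda$ by $\zeta_i^{\langle\lambda,\alpha_i^\vee\rangle}$. Then $\gmod{\kappa}$ and $\mxd{q}$ are the ind-completions of the hulls of the Verma modules in $D^b(\cH^\KM)$ and $D^b(\cH^q)$.

This is what the definitions in \cite[\S\S1, 4]{Ga1} amount to. In particular, the relative Drinfeld center that defines $\mxd q$ there has heart $\cH^q$, it is compactly generated by the Verma modules, and maps out of these are given by Frobenius reciprocity. For reductive $G$ there is one parameter $c$ for each simple factor, and $P$ is replaced by the character lattice.

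The substitution $K_i\mapsto K_i^{-1}$ identifies the mixed quantum groups for $v_i$ and $v_i^{-1}$. Hence $\mxd q\simeq\mxd{q^{-1}}$ as plain DG categories, and sign conventions for $q$ do not matter.

\subsection{Deformation}

Let $R$ be the ring of formal power series in $(\xi,\hbar)\in\mf t^*\times\C$, with fraction field $\K$. Put $\tau=\xi+\hbar\Lambda_0\in\mf h^*\otimes_\C R$. From now on $\otimes$ between $R$-modules is taken over $R$, and $\bar N=N\otimes\C$.

\paragraph{Weights}
For $\lambda\in P$ define $\hat\lambda\in\mf h^*$ by
\[\hat\lambda+\hat\rho=\lambda+\rho+c\Lambda_0-\frac{|\lambda+\rho|^2}{2c}\,\delta .\]
This is the only isotropic vector of level $c$ with finite part $\lambda+\rho$. For $\lambda\neq\mu$ put
\[a_{\lambda\mu}=(\tau,\hat\mu-\hat\lambda)\in R,\qquad \Bbbk_{\lambda\mu}=\operatorname{Frac}(R/a_{\lambda\mu}).\]
The element $a_{\lambda\mu}$ is a linear form in $(\xi,\hbar)$ that is not a multiple of $\hbar$. We call $\lambda$ and $\mu$ \emph{adjacent} if $\hat\mu-\hat\lambda$ is an integer multiple of a real root of $\tilde{\mf g}$.

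\begin{lemma}\label{lem:line}
Let $\lambda,\nu\ne\mu$.
\begin{enumerate}
\item If $a_{\nu\mu}$ vanishes in $\Bbbk_{\lambda\mu}$, then $\nu=\lambda$.
\item Let $\gamma$ be a real root and $m\ge1$. The equation $2(\hat\mu+\hat\rho+\tau,\gamma)=m(\gamma,\gamma)$ holds in $\Bbbk_{\lambda\mu}$ if and only if $\hat\mu-\hat\lambda=m\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the points $\hat\lambda,\hat\mu,\hat\nu$ lie on a line with non-isotropic direction. Such a line meets the quadric $|\Lambda+\hat\rho|^2=0$ at most twice. In (2), the constant term of the equation says that $\hat\mu-m\gamma=\hat\nu$ for some $\nu$. The linear term then says that $a_{\nu\mu}$ vanishes in $\Bbbk_{\lambda\mu}$.
\end{proof}

Fix a total order $\prec$ on $P$ such that $\lambda\prec\mu$ whenever $\hgt\lambda<\hgt\mu$, and whenever $\hgt\lambda=\hgt\mu$ and $\hat\mu-\hat\lambda\in\hat Q_+\setminus\{0\}$.

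\paragraph{Modules}
Let $\cM^\KM$ be the category of $\mf h^*$-graded $\tilde{\mf g}\otimes_\C R$-modules on which $\mf h$ acts in degree $\Lambda$ by $\Lambda+\tau$. Let $\M_\lambda$ be the Verma module generated in degree $\hat\lambda$, and $\M_\lambda^\vee$ its contragredient. Let $\Tilt$ be the category of modules that have both a finite filtration by the $\M_\lambda$ and one by the $\M_\lambda^\vee$. Each $\M_\lambda$ has a finite right resolution by such modules (Section \ref{sec:O}).

Let $\cM^q$ be the category of $P$-graded modules over $U_R=U\otimes_{\C[[\hbar]]}R$ on which $K_i$ acts in degree $\lambda$ by $v_i^{\langle\lambda+\xi,\alpha_i^\vee\rangle}$. Its Verma modules are $\M^q_\lambda=U_R^-m_\lambda$. On both sides we refer to degrees as weights.

\subsection{Standard Systems}

Let $\cM$ be $\cM^\KM$ or $\cM^q$. Without a subscript, $\Ext$ and $\RHom$ are taken in $\cM$. Let $\Delta_\lambda\in\cM$, $\lambda\in P$, be modules whose weight spaces are free of finite rank. Let $\cF$ be the exact category of modules with a \emph{flag}, meaning a finite filtration with subquotients among the $\Delta_\lambda$. The letter $L$ stands for an arbitrary $R$-module.

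\begin{definition}
A \emph{standard system} is such a family, together with an $R$-linear functor $\V$ to $R$-modules that is defined on all $N\otimes L$ with $N\in\cF$, satisfying the following.
\begin{enumerate}
\item[(S1)] The complex $\RHom(\Delta_\lambda,\Delta_\mu)$ is perfect. It is $R$ if $\lambda=\mu$ and $0$ if $\lambda\succ\mu$. Its derived tensor product with $L$ maps isomorphically to $\RHom(\Delta_\lambda,\Delta_\mu\otimes L)$.
\item[(S2)] For $\lambda\prec\mu$, the element $a_{\lambda\mu}$ kills $\Hom(\Delta_\lambda,\Delta_\mu)$ and $\Ext^1(\Delta_\lambda,\Delta_\mu)$. Moreover, $\Hom(\Delta_\lambda,\Delta_\mu\otimes\Bbbk_{\lambda\mu})\neq0$ if and only if $\lambda$ and $\mu$ are adjacent.
\item[(S3)] The functor $\V$ is exact on $\cF$, commutes with $-\otimes L$, and has $\V\Delta_\lambda\cong R$. It kills no nonzero morphism $\bar\Delta_\lambda\to\bar\Delta_\mu$.
\end{enumerate}
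\end{definition}

Perfectness and base change in (S1) extend by induction to all pairs of objects of $\cF$.

\begin{theorem}\label{thm:compare}
For any two standard systems, there is an $R$-linear equivalence of exact categories $\cF_1\simeq\cF_2$ that matches the modules $\Delta_\lambda$.
\end{theorem}

\begin{theorem}\label{thm:quantum}
The modules $\M^q_\lambda$ are part of a standard system. On its category $\cF^q$ we have $\Ext_{\cF^q}=\Ext$.
\end{theorem}

\begin{theorem}\label{thm:km}
There is a standard system $\{\W_\lambda\}$ in $\cM^\KM$ whose category $\cF^\KM$ contains $\Tilt$. Every object of $\cF^\KM$ is isomorphic in $D^b(\cF^\KM)$ to a bounded complex of tilting modules. On $\cF^\KM$ we have $\Ext_{\cF^\KM}=\Ext$.
\end{theorem}

\subsection{Proof of the Main Theorem}\label{sec:mainproof}

Let $\overline{\Tilt}$ have the objects of $\Tilt$ and the morphism spaces $\Hom(T,T')\otimes\C$. In each of the two DG categories we find compact generators that span a copy of $\overline{\Tilt}$ and have no extensions in nonzero degrees. By \cite{Ke}, each category is then equivalent to the derived category of modules over $\overline{\Tilt}$.

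\paragraph{The Affine Side}
The module $\M_\mu^\vee$ is coinduced from $\mf h$ to $\mf b$. So $\RHom(\M_\lambda,\M_\mu^\vee)$ is $R$ for $\lambda=\mu$ and $0$ otherwise. Hence $\RHom(T,T')$ is a free module in degree $0$ for $T,T'\in\Tilt$. Likewise $\bar\M_\mu^\vee$ is coinduced from the maximal torus to $I$, so the same computation holds over $\C$ in $\cH^\KM$. By induction on the two filtrations, the modules $\bar T$ have morphism spaces $\Hom(T,T')\otimes\C$ in $\cH^\KM$ and no higher extensions. They have the same hull as the Verma modules.

\paragraph{The Quantum Side}
Let $\Phi:\cF^\KM\to\cF^q$ be the equivalence of Theorem \ref{thm:compare}. Then
\[\Ext^n(\Phi T,\Phi T')=\Ext^n_{\cF^q}(\Phi T,\Phi T')=\Ext^n_{\cF^\KM}(T,T')=\Ext^n(T,T').\]
For $N,N'\in\cF^q$, the natural map $\Ext^n_{\cH^q}(\bar N,\bar N')\to\Ext^n(N,\bar N')$ is bijective. Indeed, it suffices to take $N=\M^q_\lambda$, and then both sides are $H^n(\bar U^+,\bar N')_\lambda$. By base change, the modules $\overline{\Phi T}$ have morphism spaces $\Hom(T,T')\otimes\C$ in $\cH^q$ and no higher extensions.

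By Theorem \ref{thm:km}, $\M_\lambda^q=\Phi\W_\lambda$ is isomorphic in $D^b(\cF^q)$ to a bounded complex of modules $\Phi T$. Reduction is exact on $\cF^q$, so the modules $\overline{\Phi T}$ have the same hull as the Verma modules. This proves the theorem for simple, simply connected $G$ and $c\notin\Q_{\ge0}$. The equivalence preserves the decomposition of both sides by the class of the weights in $P/Q$.

\paragraph{Positive Levels}
Let $\kappa$ correspond to $c\in\Q_{>0}$, and $\kappa'$ to $-c$. The DG categories $\gmod\kappa$ and $\gmod{\kappa'}$ are dual, and the duality takes the Verma module of weight $\lambda$ to a shift of that of weight $-\lambda-2\rho$ \cite[\S1.3]{Ga1}. The category $\gmod{\kappa'}$ is self-dual, because the contragredient is an anti-equivalence of $\overline{\Tilt}$. Therefore
\[\gmod\kappa\simeq\gmod{\kappa'}\simeq\mxd{q^{-1}}\simeq\mxd q .\]
The composite acts on $P/Q$ by $-1$. Following it by the diagram automorphism $-w_0$, we again get an equivalence that preserves classes in $P/Q$.

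\paragraph{Reductive Groups}
Both categories are direct sums over the cosets of $Q$ in the character lattice. A coset is the product of a character of the center of $\mf g$ with one root lattice coset for each simple factor. The Verma modules are external tensor products accordingly. The center contributes a line on the quantum side and a Fock module on the affine side. The Fock module has derived endomorphisms $\C$, since $\kappa$ is non-degenerate on the center. By the K\"unneth formula, each summand is the tensor product of the corresponding summands for the simply connected simple factors. These have been matched above. \qed

\begin{remark}
For simple, simply connected $G$ and $c\notin\Q_{\ge0}$, the equivalence sends $\bar\W_\lambda$ to the quantum Verma module $\bar\M^q_\lambda$, since both come from the same complex in $\Tilt$.
\end{remark}

\section{Comparison of Standard Systems}\label{sec:compare}

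Fix a standard system. By (S1), the hull of the $\Delta_\lambda$ in $D(\cM)$ has a semiorthogonal decomposition. That is, each object $N$ of the hull has a canonical finite filtration with subquotients $\Delta_\lambda\otimes\gr_\lambda N$, the larger $\lambda$ occurring in subobjects. Here $\gr_\lambda$ is a triangulated functor to perfect complexes over $R$. The object $N$ lies in $\cF$ if and only if every $\gr_\lambda N$ is free and in degree $0$. A three-term complex in $\cF$ is short exact if and only if it is so on every $\gr_\lambda$.

\subsection{Proof of Theorem \ref{thm:compare}}

\begin{lemma}\label{lem:equations}
Let $N,N'\in\cF$ and $H=\Hom_R(\V N,\V N')$. There is a submodule $J\subset H^*$ such that, for every $L$, the functor $\V$ identifies $\Hom(N,N'\otimes L)$ with the annihilator of $J$ in $H\otimes L$.
\end{lemma}

\begin{proof}
The minimal free model of $\RHom(N,N')$ lies in degrees $\ge0$, because its reduction computes $\Ext(N,\bar N')$. So $\Hom(N,N'\otimes L)=\Hom_R(C,L)$ for a finitely generated module $C$, naturally in $L$. By Yoneda's lemma, $\V$ is induced by a map $H^*\to C$. For $L=\C$ the functor $\V$ is injective on morphisms, by (S3) and induction on the two flags. So $H^*\to C$ is onto, by Nakayama's lemma. Let $J$ be its kernel.
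\end{proof}

A \emph{graded lattice} is a finite free $R$-module $X$ with a decomposition $X\otimes\K=\bigoplus_\lambda X^\lambda$. Morphisms are $R$-linear maps that preserve the decompositions. By (S1) and (S2), the module $N\otimes\K$ is a direct sum of modules $\Delta_\lambda\otimes\K$ for each $N\in\cF$, and these have only scalar morphisms between them. So $\V N$ is a graded lattice, and $\Hom(N,N'\otimes\K)$ is the space of graded elements of $H\otimes\K$. Lemma \ref{lem:equations}, for $L=\K$ and $L=R$, now shows that $\V$ is a fully faithful functor from $\cF$ to graded lattices.

Let $\p\subset R$ be a prime of height one. Call $\lambda$ and $\mu$ \emph{$\p$-adjacent} if they are adjacent and $a_{\lambda\mu}\in\p$. By Lemma \ref{lem:line}, each weight is $\p$-adjacent to at most one other. For $\lambda\prec\mu$ we have
\begin{equation}\label{eq:local}
\Ext^1(\Delta_\lambda,\Delta_\mu)_\p=\Hom(\Delta_\lambda,\Delta_\mu\otimes\K/R_\p)\xrightarrow[\V]{\ \sim\ }
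\begin{cases}\p^{-1}R_\p/R_\p&\text{if $\lambda,\mu$ are $\p$-adjacent,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, the middle term embeds in $\K/R_\p$ by Lemma \ref{lem:equations} and is killed by $a_{\lambda\mu}$. When $\p=(a_{\lambda\mu})$, it therefore equals $\Hom(\Delta_\lambda,\Delta_\mu\otimes\Bbbk_{\lambda\mu})$, and (S2) applies. Consequently, for $N\in\cF$, the module $N_\p$ is a direct sum of modules whose flags each involve a single weight or a single $\p$-adjacent pair.

\begin{lemma}\label{lem:ext}
Suppose that the flag of $N\in\cF$ involves only weights $\succ\lambda$. Let $X=\V N$. Then $\Ext^1(\Delta_\lambda,N)=\Hom(\Delta_\lambda,N\otimes\K/R)$, and the image of this module in $X\otimes\K/R$ depends only on the graded lattice $X$.
\end{lemma}

\begin{proof}
The equality holds because $\Hom$ and $\Ext^1$ from $\Delta_\lambda$ to $N\otimes\K$ vanish. By Lemma \ref{lem:equations}, the image is cut out by linear equations over $R$. Since $\K/R$ embeds in $\prod_\p\K/R_\p$, these equations can be tested in each $X\otimes\K/R_\p$. There they cut out $\Hom(\Delta_\lambda,N\otimes\K/R_\p)$.

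By \eqref{eq:local}, this group is zero if no weight is $\p$-adjacent to $\lambda$. If $\mu$ is $\p$-adjacent to $\lambda$, only the summand of $N_\p$ belonging to $\{\lambda,\mu\}$ contributes. As $\lambda$ does not occur in $N$, that summand is a sum of copies of $(\Delta_\mu)_\p$. So the group is $(X_\p\cap X^\mu)\otimes\p^{-1}R_\p/R_\p$. In both cases it depends only on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
We show by induction on the length of a flag that $\V_1$ and $\V_2$ have the same essential image. A nonzero $N_1\in\cF_1$ is an extension of $\Delta_\lambda^{\oplus n}$ by a module $N_1'$ whose flag involves only weights $\succ\lambda$. By induction, $X=\V_1N_1'$ is isomorphic to $\V_2N_2'$ for some $N_2'\in\cF_2$.

The extension is the pullback of $N_1'\otimes\K\to N_1'\otimes\K/R$ along a map from $\Delta_\lambda^{\oplus n}$. That map is given by elements $x_1,\dots,x_n\in X\otimes\K/R$, and
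\[\V_1N_1=\Big\{(y,z)\in(X\otimes\K)\oplus R^n:\ y\equiv\sum z_kx_k \bmod X\Big\},\]
with $R^n$ in degree $\lambda$. By Lemma \ref{lem:ext}, the same $x_k$ define an extension of $\Delta_\lambda^{\oplus n}$ by $N_2'$ in $\cF_2$. It has the same graded lattice.

By symmetry the images agree, so $\cF_1\simeq\cF_2$. Finally, $\gr_\lambda N$ is the $\lambda$-th subquotient of the filtration $\V N\cap\bigoplus_{\mu\succeq\lambda}(\V N)^\mu$. So the equivalence preserves and reflects short exact sequences.
\end{proof}

\subsection{Higher Extensions}

\begin{lemma}\label{lem:onto}
If the maps $\Ext^n_\cF(N,N')\to\Ext^n(N,N')$ are surjective for all $n$ and all $N,N'\in\cF$, then they are bijective.
\end{lemma}

\begin{proof}
They are bijective for $n\le1$. Assume bijectivity in degree $n$, and let $x\in\Ext_\cF^{n+1}(N,N')$ map to zero. Write $x=\partial y$ for an exact sequence $0\to N_1\to N_0\to N\to0$ in $\cF$ and some $y\in\Ext^n_\cF(N_1,N')$. Since $\partial y=0$ in $\cM$, the class $y$ extends to $N_0$ in $\cM$, hence in $\cF$. So $x=0$.
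\end{proof}

\begin{lemma}\label{lem:tilt}
Let $\mathcal T\subset\cF$ be a full additive subcategory whose objects have no higher extensions in $\cM$, and whose hull in $D(\cM)$ contains $\cF$. Then every object of $\cF$ is isomorphic in $D^b(\cF)$ to a bounded complex in $\mathcal T$, and $\Ext_\cF=\Ext$.
\end{lemma}

\begin{proof}
The functor $K^b(\mathcal T)\to D(\cM)$ is fully faithful. So each $N\in\cF$ is isomorphic in $D(\cM)$ to a bounded complex $T^\bullet$ in $\mathcal T$. The complex of free modules $\gr_\lambda T^\bullet$ has cohomology $\gr_\lambda N$, which is free and in degree $0$. Hence this complex splits.

Suppose the last term of $T^\bullet$ has positive degree. Then the last differential is split surjective on every $\gr_\lambda$, so its fiber lies in $\cF$. In other words, it is a surjection with kernel in $\cF$, and we can shorten the complex without changing it in $D^b(\cF)$. The dual argument applies at the other end. Repeating, we get $T^\bullet\cong N$ in $D^b(\cF)$.

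Every morphism $N\to N'[n]$ in $D(\cM)$ is a chain map between two such complexes. So it comes from $D^b(\cF)$, and Lemma \ref{lem:onto} applies.
\end{proof}

\section{The Quantum Side}\label{sec:quantum}

This section proves Theorem \ref{thm:quantum}.

\subsection{Verma Modules}\label{sec:qverma}

Induction from $U^+_R$ is exact. So $\RHom(\M^q_\lambda,N)$ is the weight $\lambda$ part of the reduced bar complex that computes $H^*(U^+_R,N)$. For $N=\M^q_\mu\otimes L$, this is a bounded complex of finite free modules, tensored with $L$. It vanishes unless $\mu-\lambda\in Q_+$, and equals $L$ if $\lambda=\mu$. This proves (S1).

A module lies in $\cF^q$ if and only if it is finitely generated and graded free over $U^-_R$, since a generator of maximal weight is singular. Finitely generated graded projective $U_R^-$-modules are free. Hence $\cF^q$ is closed under direct summands and under kernels of surjections.

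Let $Y\subset P$ be a finite union of sets $\mu-Q_+$. Take the free $U^+_R$-module on a generator of weight $\lambda$, divide by all weight spaces outside $Y$, and induce. This gives a module $\mathsf P_{\lambda,Y}\in\cF^q$ such that
\[\RHom(\mathsf P_{\lambda,Y},N)=N_\lambda\quad\text{whenever all weights of $N$ lie in $Y$.}\]
So for $N,N'\in\cF^q$ there is an exact sequence $0\to N_1\to N_0\to N\to0$ in $\cF^q$ with $\Ext^{>0}(N_0,N')=0$. By dimension shifting, $\Ext^n_{\cF^q}\to\Ext^n$ is surjective for all $n$. By Lemma \ref{lem:onto} it is bijective.

\subsection{Codimension One}

The quantum Casimir operator \cite[\S6.1]{Lu} is a sum over dual bases of $U^-$ and $U^+$, so it is defined over $R$. It gives a natural endomorphism of the objects of $\cF^q$. On singular vectors of weight $\lambda$ it acts by
\[\theta_\lambda=\exp\frac{\pi\sqrt{-1}\,|\lambda+\rho+\xi|^2}{c+\hbar}.\]
Writing $\hat\mu-\hat\lambda=\mu-\lambda+n\delta$, we find
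\begin{equation}\label{eq:casimir}
\theta_\mu/\theta_\lambda=\exp\Big(2\pi\sqrt{-1}\,\Big(\frac{a_{\lambda\mu}}{c+\hbar}-n\Big)\Big).
\end{equation}
So $\theta_\mu-\theta_\lambda$ is a unit if $n\notin\Z$, and a unit times $a_{\lambda\mu}$ if $n\in\Z$. This gives the first assertion of (S2).

It also shows, with Lemma \ref{lem:line}(1), that a singular vector of $\M^q_\mu\otimes\Bbbk_{\lambda\mu}$ has weight $\mu$ or $\lambda$. Thus the $\Hom$ in (S2) is nonzero exactly when this module is reducible. The field $\Bbbk_{\lambda\mu}$ contains $\C((\hbar))$, so over it we have the usual quantum group with generic parameter. By the determinant formula \cite[Proposition 1.9]{DK}, the module is reducible if and only if
\[v_\alpha^{2(\langle\mu+\rho+\xi,\alpha^\vee\rangle-m)}=1\quad\text{in }\Bbbk_{\lambda\mu}\]
for some positive root $\alpha$ of $\mf g$ and some $m\ge1$. Taking logarithms, this is the equation of Lemma \ref{lem:line}(2) for a root $\gamma=\alpha+k\delta$ with $k\in\Z$. For $\lambda\prec\mu$, it therefore has a solution exactly when $\lambda$ and $\mu$ are adjacent. This proves (S2).

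\subsection{The Whittaker Functor}\label{sec:whit}

Order the simple roots. Let $\mathcal A$ be the $\C[[\hbar]]$-algebra with invertible generators $x_i$ of weight $-\alpha_i$ and relations $x_ix_j=v_i^{a_{ij}}x_jx_i$ for $i<j$. The $x_i$ satisfy the Serre relations, because
\[\sum_k(-1)^k{n\brack k}_iv_i^{\pm k(n-1)}=0\qquad(n\ge1).\]
So $F_i\mapsto x_i$ defines a graded homomorphism $\psi:U^-\to\mathcal A$. Let $\V N$ be the sum of the weight spaces of $\mathcal A\otimes_{U^-}N$ over a fixed set of representatives for $P/Q$.

This functor is exact on $\cF^q$, commutes with $-\otimes L$, and has rank one on Verma modules. It takes a morphism $m_\lambda\mapsto um_\mu$ to right multiplication by $\psi(u)$. So (S3) follows from the next statement.

\begin{proposition}\label{prop:whit}
If $um_\mu\in\bar\M^q_\mu$ is a nonzero singular weight vector, where $u\in\bar U^-$, then $\psi(u)\neq0$.
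\end{proposition}

Let $\ell_i\in\Z_{>0}\cup\{\infty\}$ be the order of $\zeta_i^2$. If $a=\langle\mu+\rho,\alpha_i^\vee\rangle\ge1$, then $F_i^am_\mu$ is singular modulo $\xi$. It generates a submodule $\bar\M^q_{s_i\cdot\mu}\subset\bar\M^q_\mu$, since $\bar U^-$ is a domain.

\begin{lemma}\label{lem:sl2}
Suppose $1\le a=\langle\mu+\rho,\alpha_i^\vee\rangle\le\ell_i$. Then every singular vector of $\bar\M^q_\mu$ whose weight pairs negatively with $\alpha_i^\vee$ lies in $\bar\M^q_{s_i\cdot\mu}$.
\end{lemma}

\begin{proof}
Set $\xi=0$ and consider the $U$-module $N=U^-m_\mu/U^-F_i^am_\mu$. It is free over $\C[[\hbar]]$, because right multiplication by $F_i^a$ is injective on $\bar U^-$. We claim that the divided powers $F_i^{(n)}$ preserve the lattice $N\subset N[\hbar^{-1}]$, and that each vector is killed by them for $n\gg0$.

For $j\ne i$, the quantum binomial theorem and the Serre relation give
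\[F_i^{(n)}F_j=\sum_{k=0}^{\min(n,-a_{ij})}v_i^{\,*}\ \frac{\operatorname{ad}(F_i)^k(F_j)}{[k]_i!}\,F_i^{(n-k)},\]
where $\operatorname{ad}$ is the $v$-commutator and $*$ denotes an integer. The factors $[k]_i!$ here are units, by \eqref{eq:small}. So for $y\in U^-$ we have $F_i^{(n)}y\in\sum_{k\le C}U^-F_i^{(n-k)}$, with $C$ depending only on $y$. Now $F_i^{(k)}m_\mu$ is zero in $N[\hbar^{-1}]$ for $k\ge a$. It lies in $N$ for $k<a\le\ell_i$, as $[k]_i!$ is then a unit. The claim follows.

Thus $E_i^{(n)}$ and $F_i^{(n)}$ both act on $\bar N$. Let $x\in\bar N$ be singular, with weight pairing to $-m<0$ with $\alpha_i^\vee$. For $n\gg0$,
\[0=E_i^{(n)}F_i^{(n)}x={-m\brack n}_ix=(-1)^n\prod_{k=1}^{m-1}\frac{[n+k]_i}{[k]_i}\,x .\]
If $\ell_i$ is finite, take $n$ divisible by it. Then $[n+k]_i$ and $[k]_i$ vanish to the same order at $\hbar=0$. So the product is a unit, and $x=0$.
\end{proof}

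\begin{proof}[Proof of Proposition \ref{prop:whit}]
Let $um_\mu$ have weight $\lambda=\mu-\beta$. The case $\beta=0$ is trivial, so let $\beta\neq0$. Once $i$ is chosen, we write $a=\langle\mu+\rho,\alpha_i^\vee\rangle$ and $b=\langle\lambda+\rho,\alpha_i^\vee\rangle$. If $b>0$, then $F_i^bum_\mu$ is a nonzero singular vector of weight $s_i\cdot\lambda$.

\emph{Case $c\in\Q$.} We induct on $\hgt\beta$, for all $\mu$ at once. Since $(\beta,\beta)>0$, there is an $i$ with $\langle\beta,\alpha_i^\vee\rangle>0$, that is, $a>b$. Adding $\ell_i$ times the $i$-th fundamental weight to $\mu$ changes the eigenvalues of $K_i$ at most by a sign. The automorphism $(K_i,E_i)\mapsto(-K_i,-E_i)$ absorbs this sign, so $um_\mu$ remains singular. We may therefore assume $1\le a\le\ell_i$.

Put $b^+=\max(b,0)$, so that $b^+<a$. The vector $F_i^{b^+}um_\mu$ is nonzero and singular, and its weight pairs to $-|b|-1$ with $\alpha_i^\vee$. By Lemma \ref{lem:sl2},
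\[F_i^{b^+}u=u'F_i^a,\]
where $u'm_{s_i\cdot\mu}$ is nonzero and singular. The weight of $u'$ is $-\beta'$ with $\hgt\beta'=\hgt\beta+b^+-a<\hgt\beta$. So $\psi(u')\neq0$ by induction, and hence $\psi(u)\ne0$.

\emph{Case $c\notin\Q$.} Multiplying $u$ on the left by successive powers $F_i^b$, we may assume that $\lambda+\rho$ is antidominant. Keeping $\lambda$ fixed, we induct on $\hgt\beta$. By \eqref{eq:casimir}, $|\lambda+\rho|=|\mu+\rho|$, so $2(\mu+\rho,\beta)=(\beta,\beta)>0$. Hence $a>0\ge b$ for some $i$. Lemma \ref{lem:sl2} gives $u=u'F_i^a$ with $u'm_{s_i\cdot\mu}$ singular, and the induction applies.
\end{proof}

\section{The Kac--Moody Side}\label{sec:km}

This section proves Theorem \ref{thm:km}.

\subsection{Deformed Category \texorpdfstring{$\cO$}{O}}\label{sec:O}

Let $w$ be an element of the affine Weyl group and $\mu\in P$. Then
\begin{equation}\label{eq:finite}
\{\lambda\in P:\ \hat\mu-\hat\lambda\in w\hat Q_+\}\quad\text{is finite.}
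\end{equation}
Indeed, for $c\notin\Q$ the condition forces $|\lambda+\rho|=|\mu+\rho|$. For $c<0$ it bounds $\langle\hat\lambda,wD\rangle$ from above, and this is a quadratic function of $\lambda$ with positive definite leading term.

Write $\lambda\le\mu$ if $\hat\mu-\hat\lambda\in\hat Q_+$. This order differs from $\prec$. Let $S\subset P$ be a finite ideal for $\le$, and let $L_\lambda$ be the simple quotient of $\M_\lambda$. Let $\cO_S\subset\cM^\KM$ consist of the modules with finitely generated weight spaces whose simple subquotients are among the $L_\lambda$ with $\lambda\in S$. We use two standard facts.
\begin{itemize}
\item Each $L_\lambda$ with $\lambda\in S$ has a projective cover in $\cO_S$, and this cover has a finite Verma flag obeying BGG reciprocity \cite[2.4, 2.7]{Fi1}. So $\cO_S$ is a highest weight category over $R$.
\item Consequently each $\M_\lambda$ embeds in a tilting module $T_\lambda$, with cokernel filtered by modules $\M_\mu$ with $\mu<\lambda$ \cite[Proposition 4.26]{Ro}.
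\end{itemize}

\begin{lemma}\label{lem:generate}
For each $\lambda\in S$, let $X_\lambda\in\cO_{\{\mu\le\lambda\}}$ have $\hat\lambda$-weight space isomorphic to $R$. Then $\cO_S$ lies in the hull of the $X_\lambda$.
\end{lemma}

\begin{proof}
Let $\lambda\in S$ be maximal and $N\in\cO_S$. The maps $\M_\lambda\to X_\lambda$ and $\M_\lambda\otimes N_{\hat\lambda}\to N$ have kernels and cokernels in $\cO_{S\setminus\{\lambda\}}$. The $R$-module $N_{\hat\lambda}$ has a finite free resolution. Now induct on $|S|$.
\end{proof}

\subsection{Wakimoto Modules}

Let $t$ be the translation in the affine Weyl group with $t(\beta+n\delta)=\beta+(n-2\hgt\beta)\delta$ for $\beta\in Q$. The positive roots that $t^{-m}$ makes negative are the $-\alpha+k\delta$ with $\alpha>0$ and $1\le k\le2m\hgt\alpha$. So repeating a reduced word for $t$ gives an infinite reduced word $s_{i_1}s_{i_2}\cdots$. Put
\[w_j=s_{i_1}\cdots s_{i_j},\qquad\gamma_j=w_{j-1}\alpha_{i_j},\qquad\sigma_j=\gamma_1+\dots+\gamma_j=\hat\rho-w_j\hat\rho .\]
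The $\gamma_j$ list the roots $-\alpha+k\delta$ with $\alpha>0$ and $k\ge1$. Let $e_j,f_j$ be $\mf{sl}_2$-generators of weights $\pm\gamma_j$. Put $\mf b_j=w_j\mf b$, $\mf n_j=w_j\mf n$ and $\mf n_j^-=w_j\mf n^-$. The subalgebra $\mf a_j=\mf n\cap\mf n_j^-$ has basis $e_1,\dots,e_j$. Let $\M^j_\lambda$ be the Verma module for $\mf b_j$ with highest weight $\hat\lambda+\sigma_j$.

The operator $\operatorname{ad}e_j$ is locally nilpotent, so the powers of $e_j$ form an Ore set. Define a triangulated functor on $D(\cM^\KM)$ by
\[\Gamma_jN=\operatorname{Cone}\big(N\to N[e_j^{-1}]\big).\]

\begin{lemma}\label{lem:char}
For $0\le k\le j$, the object $\Gamma_{k+1}\cdots\Gamma_j\M^j_\lambda$ is a module. Its weight spaces are free, and it has the character of $\M^k_\lambda$.
\end{lemma}

\begin{proof}
By PBW, we have $U(\mf a_k)[e_k^{-1}]/U(\mf a_k)=\bigoplus_{n\ge1}U(\mf a_{k-1})e_k^{-n}$. So $\Gamma_k$ turns a module that is free over $U(\mf a_k)\otimes_\C R$ into one that is free over $U(\mf a_{k-1})\otimes_\C R$. Start from $\M^j_\lambda$, with highest weight vector $m$. We find that our module has the basis
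\[e_1^{m_1}\cdots e_k^{m_k}\,e_{k+1}^{-n_{k+1}}\cdots e_j^{-n_j}\,y\,m\qquad(m_r\ge0,\ n_r\ge1),\]
where $y$ runs over a basis of $U(\mf n^-\cap\mf n_j^-)$. This gives the stated character.
\end{proof}

\begin{lemma}\label{lem:ff}
Let $N,N'\in\cM^\KM$. Suppose that $N'_{\Lambda-n\gamma_k}=0$ for every $\Lambda$ and all $n\gg0$. Then $\Gamma_k$ induces an isomorphism $\RHom(N,N')\cong\RHom(\Gamma_kN,\Gamma_kN')$.
\end{lemma}

\begin{proof}
We have $\RHom(\Gamma_kN,N'[e_k^{-1}])=0$, since localization kills $\Gamma_kN$. It remains to show that $\RHom(N[e_k^{-1}],N')=0$. Resolving $N$, we may assume that it is the projective module $\mathsf F_\Lambda$ representing the weight space $\Lambda$. Then $N[e_k^{-1}]=\operatorname{colim}_n\mathsf F_{\Lambda-n\gamma_k}$. So the complex in question is $R\!\lim_nN'_{\Lambda-n\gamma_k}=0$.
\end{proof}

The vector $e_j^{-1}m\in\Gamma_j\M^j_\lambda$ is singular for $\mf b_{j-1}$, so it defines a map $\M^{j-1}_\lambda\to\Gamma_j\M^j_\lambda$. This map is induced from the minimal parabolic $\mf b_{j-1}+\mf b_j$, and there
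\[f_j^n\,e_j^{-1}m=n!\,(a-1)\cdots(a-n)\,e_j^{-n-1}m,\qquad a=\langle\hat\lambda+\hat\rho+\tau,\gamma_j^\vee\rangle .\]
So it is an isomorphism unless the constant term of $a$ is a positive integer. For $\gamma_j=-\alpha+k\delta$, that constant term is $2(kc-(\lambda+\rho,\alpha))/(\alpha,\alpha)$. It is irrational if $c\notin\Q$, and negative for large $j$ if $c<0$. Hence
\[\W_\lambda:=\Gamma_1\cdots\Gamma_j\M^j_\lambda\qquad(j\gg0)\]
does not depend on $j$. We call it the Wakimoto module; no other description of it will be used. Since $-\gamma_k$ is a positive root for $\mf b_k$, Lemmas \ref{lem:char} and \ref{lem:ff} give
\begin{equation}\label{eq:wak}
\RHom(\W_\lambda,\W_\mu\otimes L)=\RHom(\M^j_\lambda,\M^j_\mu\otimes L)\qquad(j\gg0).
\end{equation}

\paragraph{Proof of (S1)}
The right side of \eqref{eq:wak} is one weight component of the Chevalley complex of $\mf n_j$. It is a bounded complex of finite free modules, tensored with $L$. It equals $L$ for $\lambda=\mu$, and vanishes unless $\hat\mu-\hat\lambda\in w_j\hat Q_+$. Take $w_j=t^m$. If the complex is not acyclic, then $\hat\mu-\hat\lambda+2m\hgt(\mu-\lambda)\delta\in\hat Q_+$ for all large $m$. This implies $\lambda\preceq\mu$.

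\paragraph{Proof of (S2)}
The Casimir operator for $\mf b_j$ acts on $\M^j_\lambda$ by $|\hat\lambda+\hat\rho+\tau|^2$, up to a constant independent of $\lambda$. The eigenvalues for $\mu$ and $\lambda$ differ by $2a_{\lambda\mu}$, which gives the first assertion.

By the same operator and Lemma \ref{lem:line}(1), a singular vector of $\M^j_\mu\otimes\Bbbk_{\lambda\mu}$ has weight $\hat\mu+\sigma_j$ or $\hat\lambda+\sigma_j$. By \cite[Theorem 1]{KK}, this module is reducible if and only if $2(\hat\mu+\hat\rho+\tau,\gamma)=m(\gamma,\gamma)$ in $\Bbbk_{\lambda\mu}$, for some positive root $\gamma$ of $\mf b_j$ and some $m\ge1$. Imaginary roots cannot occur, as $c\neq0$. So the condition is $\hat\mu-\hat\lambda=m\gamma$, by Lemma \ref{lem:line}(2). A root $\alpha+k\delta$ with $\alpha>0$ is positive for $\mf b_j$ once $j$ is large. So for $\lambda\prec\mu$ the condition is adjacency.

\medskip
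By (S1), the Casimir operator acts on $\W_\lambda$ by a scalar. This scalar is the eigenvalue on the highest weight space $\hat\lambda$. Hence $\W_\lambda\in\cO_{\{\mu\le\lambda\}}$.

\subsection{The Antidominant Functor}

Let $\cO^j$ be the category of finite length modules whose composition factors are simple quotients of modules $\bar\M^j_\lambda$. By the Casimir operator and \eqref{eq:finite}, it contains the $\bar\M^j_\lambda$ and lies in their hull. For $N\in\cO^j$, let $\rk N$ be the number of composition factors that are Verma modules for $\mf b_j$. It depends only on the character of $N$.

\begin{lemma}\label{lem:rank}
We have $\rk\bar\M^j_\lambda=1$. For $j\ge1$, if $N\in\cO^j$ has rank zero, then the cohomology modules of $\Gamma_jN$ lie in $\cO^{j-1}$ and have rank zero.
\end{lemma}

\begin{proof}
A simple submodule of $\bar\M^j_\lambda$ is a highest weight module without $U(\mf n_j^-)$-torsion, so it is a Verma module. Thus the rank is at least one. Give $\mf n_j^-$ the principal grading. Its graded pieces have bounded dimension, so the Poincar\'e series $\Pi(x)$ of $U(\mf n_j^-)$ converges for $0<x<1$. Two Verma composition factors would give $(x^k+x^l)\Pi(x)\le\Pi(x)$ for some $k,l$. This fails for $x$ near $1$.

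The module $\Gamma_j\bar\M^j_\lambda$ has the character of $\bar\M^{j-1}_\lambda$. So for every $N\in\cO^j$, the cohomology of $\Gamma_jN$ lies in $\cO^{j-1}$, and the alternating sum of its ranks is $\rk N$. It suffices to treat simple $N$. Then $e_j$ acts either injectively or locally nilpotently, so $\Gamma_jN$ has only one cohomology module.
\end{proof}

Exhaust $P$ by finite ideals $S_1\subset S_2\subset\cdots$. Let $\mathsf P_n$ be the sum of the projective covers in $\cO_{S_n}$ of those $L_\lambda$ that are Verma modules. The largest quotient of $\mathsf P_{n+1}$ lying in $\cO_{S_n}$ is isomorphic to $\mathsf P_n$. Fix such surjections and put
\[\V=\operatorname{colim}_n\Hom(\mathsf P_n,-).\]
On $\cO_{S_n}$ this is the exact functor $\Hom(\mathsf P_n,-)$. It commutes with $-\otimes L$, and $\dim\V N=\rk N$ for $N\in\cO^0$. So $\V\W_\lambda$ is finitely generated and flat, hence free, of rank $\rk\bar\W_\lambda=\rk\bar\M_\lambda=1$.

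\paragraph{Proof of (S3)}
It remains to consider a nonzero morphism $\phi:\bar\W_\lambda\to\bar\W_\mu$. By Lemma \ref{lem:ff}, $\phi=\Gamma_1\cdots\Gamma_j(\phi')$ for a nonzero map $\phi':\bar\M^j_\lambda\to\bar\M^j_\mu$ with $j$ large. The map $\phi'$ is injective, so its cokernel has rank zero. By Lemma \ref{lem:rank}, the cohomology of the cone of $\phi$ has rank zero too. Hence $\V\phi$ is an isomorphism.

\subsection{Tilting Modules}

\begin{proposition}\label{prop:tiltflag}
Every $T\in\Tilt$ lies in $\cF^\KM$.
\end{proposition}

\begin{proof}
Choose $S$ with $T\in\cO_S$. By Lemma \ref{lem:generate}, $T$ lies in the hull of the $\W_\lambda$ with $\lambda\in S$. Choose one $j$ that computes all of these.

Let $k\le j$. A module on which $e_k$ is invertible has no $\mf n_j^-$-homology, because localization at $e_k$ is flat and kills the trivial module. So $\Gamma_k$ shifts $\mf n_j^-$-homology by one degree. Therefore $H_*(\mf n_j^-,\W_\lambda)$ is a single copy of $R$, in degree $j$ and weight $\hat\lambda+\sigma_j$. It follows that $\gr_\lambda T$ is the weight $\hat\lambda+\sigma_j$ part of the chain complex $C_*(\mf n_j^-,T)[-j]$. As $\gr_\lambda T$ is perfect, it suffices to show that $H_n(\mf n_j^-,\bar T)=0$ for $n\neq j$.

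For a subalgebra $\mf s\subset\mf n_j^-$, there is the Hochschild--Serre spectral sequence
\[E^1_{p,r}=H_r\big(\mf s,\ \textstyle\bigwedge^p(\mf n_j^-/\mf s)\otimes_\C\bar T\big)\ \Longrightarrow\ H_{p+r}(\mf n_j^-,\bar T).\]
First take $\mf s=\mf n^-\cap\mf n_j^-$, which has codimension $j$. The Verma flag makes $\bar T$ free over $U(\mf s)$. So only terms with $r=0$ and $p\le j$ occur, and the homology vanishes for $n>j$.

Next take $\mf s=\mf a_j$, the Lie algebra of a unipotent group $A$ of dimension $j$. The dual Verma flag makes $\bar T$ a sum of copies of $\C[A]$. The same then holds for its tensor product with any rational $A$-module, such as $\bigwedge^p(\mf n_j^-/\mf s)$. Since $H_r(\mf a_j,\C[A])=H^{j-r}_{\mathrm{dR}}(A)$, only $r=j$ occurs. So the homology vanishes for $n<j$.
\end{proof}

Tilting modules have no higher extensions, as we saw in Section \ref{sec:mainproof}. Their hull contains every $\W_\lambda$, by Lemma \ref{lem:generate} applied to the $T_\lambda$. So Lemma \ref{lem:tilt} applies to $\mathcal T=\Tilt$, and Theorem \ref{thm:km} follows. \qed

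\appendix
\section{Appendix: The Serre Presentation}\label{app}

\subsection{Agreement of the Definitions}

This appendix serves only to match our $\bar U^-$ with the algebra of \cite[\S2.8]{CF}. That algebra is defined under the assumptions of \cite[\S2.7]{CF}. Besides \eqref{eq:small}, these require the order $\ell_\alpha$ of $q(\alpha)$ to be at least $h-1$ for short roots and at least $h^\vee-1$ for long roots. Equivalently,
\begin{equation}\label{eq:adm}
\langle\rho,\alpha^\vee\rangle\le\ell_\alpha\quad\text{for all }\alpha>0 .
\end{equation}
Chen and Fu attribute the following fact to \cite[Remark 3.3.7]{Ga2}. We include a proof along the lines of Kostant's theorem \cite{Ko}.

\begin{proposition}
Under \eqref{eq:small} and \eqref{eq:adm}, the Serre relations present $\bar U^-$.
\end{proposition}

\begin{proof}
We may assume $c\notin\Q_{\ge0}$. Let $\mathcal W$ be the group generated by the reflections in the hyperplanes $\langle x,\alpha^\vee\rangle\in\ell_\alpha\Z$. For $c\notin\Q$ we take the finite Weyl group.

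If $\hat\mu-\hat\lambda=m(\alpha+k\delta)$ with $m\ne0$, then $m=\langle\mu+\rho,\alpha^\vee\rangle+r$, where $r=2kc/(\alpha,\alpha)$ is an integer and $q(\alpha)^r=1$. So adjacent weights lie in the same dot orbit of $\mathcal W$. For $N\in\cF^q$, the projections of $N\otimes\K$ given by the orbits preserve every $N_\p$, by \eqref{eq:local}. Hence they preserve $N=\bigcap_\p N_\p$.

Apply this to the modules $\mathsf P_{\lambda,Y}$ of Section \ref{sec:qverma}, with $Y=-Q_+$. Their reductions are projective generators for the modules in $\cH^q$ with weights in $Y$, and morphisms between them commute with reduction. So that category splits according to orbits. The trivial module therefore has a resolution by modules with Verma flags in the orbit $\mathcal W\cdot0$. Hence every weight $-\beta$ of $\Tor_2^{\bar U^-}(\C,\C)$ satisfies $\rho-\beta\in\mathcal W\rho$. By \eqref{eq:adm}, the points $0$ and $\rho$ lie in one closed alcove, so $|\rho-\beta|\ge|\rho|$.

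By the PBW filtration, the weights of $\Tor_2$, with multiplicity, are among the sums $-\beta$ of two distinct negative roots. For such a sum, $\rho-\beta$ is a weight of the simple $\mf g$-module with highest weight $\rho$. So $|\rho-\beta|\le|\rho|$. Equality holds only if $\rho-\beta=w\rho$ with $\ell(w)=2$, and then the sum occurs once.

Thus a minimal set of relations for $\bar U^-$ has at most one element in each weight $s_is_j\cdot0=-(1-a_{ij})\alpha_i-\alpha_j$, and no others. The Serre relations are nonzero elements of these weights, and distinct such weights are incomparable. So they form a minimal set of relations.
\end{proof}

\begin{thebibliography}{CDR}
\bibitem[AJS]{AJS} H.~H. Andersen, J.~C. Jantzen, W. Soergel, \emph{Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).
\bibitem[Ara]{Ara} T. Arakawa, \emph{Two-sided BGG resolutions of admissible representations}, Represent. Theory 18 (2014); arXiv:1207.4276.
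\bibitem[Ark]{Ark} S. Arkhipov, \emph{A new construction of the semi-infinite BGG resolution}, preprint (1996).
\bibitem[AB]{AB} S. Arkhipov, R. Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).
\bibitem[CDR]{CDR} J. Campbell, G. Dhillon, S. Raskin, \emph{Fundamental local equivalences in quantum geometric Langlands}, Compos. Math. 157 (2021), 2699--2732.
\bibitem[CF]{CF} L. Chen, Y. Fu, \emph{An extension of the Kazhdan--Lusztig equivalence}, arXiv:2111.14606.
\bibitem[DK]{DK} C. De Concini, V. Kac, \emph{Representations of quantum groups at roots of 1}, Progr. Math. 92 (1990), 471--506.
\bibitem[Fi1]{Fi1} P. Fiebig, \emph{Centers and translation functors for the category $\cO$ over Kac--Moody algebras}, Math. Z. 243 (2003), 689--717.
\bibitem[Fi2]{Fi2} P. Fiebig, \emph{The combinatorics of category $\cO$ over symmetrizable Kac--Moody algebras}, Transform. Groups 11 (2006); arXiv:math/0305378.
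\bibitem[Ga1]{Ga1} D. Gaitsgory, \emph{A conjectural extension of the Kazhdan--Lusztig equivalence}, Publ. RIMS 57 (2021), 1227--1376.
\bibitem[Ga2]{Ga2} D. Gaitsgory, \emph{On factorization algebras arising in the quantum geometric Langlands theory}, Adv. Math. 391 (2021); arXiv:1909.09775.
\bibitem[Ja]{Ja} J.~C. Jantzen, \emph{Lectures on quantum groups}, Grad. Stud. Math. 6, AMS (1996).
\bibitem[KK]{KK} V. Kac, D. Kazhdan, \emph{Structure of representations with highest weight of infinite-dimensional Lie algebras}, Adv. Math. 34 (1979), 97--108.
\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \emph{Tensor structures arising from affine Lie algebras I--IV}, J. Amer. Math. Soc. 6 (1993) and 7 (1994).
\bibitem[Ke]{Ke} B. Keller, \emph{Deriving DG categories}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994), 63--102.
\bibitem[Ko]{Ko} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961), 329--387.
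\bibitem[Lo1]{Lo1} I. Losev, \emph{Quantum category O vs affine Hecke category}, arXiv:2310.03153.
\bibitem[Lo2]{Lo2} I. Losev, \emph{Lazy approach to categories O}, lecture notes, \url{https://gauss.math.yale.edu/~il282/AQO11.pdf}.
\bibitem[Lu]{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Progr. Math. 110, Birkh\"auser (1993).
\bibitem[Ro]{Ro} R. Rouquier, \emph{$q$-Schur algebras and complex reflection groups}, Mosc. Math. J. 8 (2008), 119--158.
\bibitem[Se]{Se} A. Sevostyanov, \emph{Regular nilpotent elements and quantum groups}, Comm. Math. Phys. 204 (1999).
\bibitem[Si]{Si} Q. Situ, \emph{On the category $\cO$ of a hybrid quantum group}, arXiv:2211.03130; \emph{Category $\cO$ for hybrid quantum groups and non-commutative Springer resolutions}, arXiv:2308.07028.
\bibitem[So]{So} W. Soergel, \emph{Kategorie $\cO$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. 3 (1990), 421--445.
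\bibitem[Vo]{Vo} A. Voronov, \emph{Semi-infinite homological algebra}, Invent. Math. 113 (1993), 103--146.
\bibitem[Ya]{Ya} R. Yang, \emph{Twisted Whittaker category on affine flags and the category of representations of the mixed quantum group}, Compos. Math. 160 (2024).
\end{thebibliography}

\end{document}
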